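# Symmetry breaking for overdetermined elliptic problems: from the cylinder to a chain of balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the equation $-\Delta u=f(u)$, with zero Dirichlet data and constant Neumann data, in periodic domains of revolution of $\mathbb R^N$, $N\ge2$. For a large class of nonlinearities we prove that the branch of solutions bifurcating from the straight cylinder continues until the domain becomes a chain of tangent balls, and that every intermediate neck radius occurs. Sharper statements are given for Serrin's torsion problem and for the first Dirichlet eigenvalue.

## 1. Introduction and main results

We are concerned with the overdetermined problem

$$
\begin{cases}-\Delta u=f(u),\quad u>0&\text{in }\Omega,\\ u=0,\quad |\nabla u|=c&\text{on }\partial\Omega,\end{cases}\tag{1.1}
$$

where the domain $\Omega\subset\mathbb R^N$, $N=n+1\ge2$, and the constant $c>0$ are among the unknowns. We assume that, for some $\beta\in(0,1)$,

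$$f\in C^{1,\beta}_{loc}([0,+\infty)),\qquad f(0)\ge0.\tag{1.2}$$

For $f\equiv1$, problem (1.1) describes the torsion of a bar and viscous flow in a pipe. For $f(s)=s$ it characterizes the critical domains of the first Dirichlet eigenvalue under a volume constraint.

Serrin [Se] proved that a bounded smooth domain carrying a solution is a ball. Berestycki, Caffarelli and Nirenberg [BCN1] conjectured a similar rigidity for unbounded domains. Sicbaldi [Si] disproved this for $f(s)=s$, with periodic perturbations of a cylinder. Local branches of such domains were then obtained by Schlenk and Sicbaldi [SS] for $f(s)=s$, by Fall, Minlend and Weth [FMW] for $f\equiv1$, and by Ruiz, Sicbaldi and Wu [RSW] for general $f$ under a nondegeneracy assumption. For nonlinearities of Allen–Cahn type, del Pino, Pacard and Wei [DPW] found domains close to large dilations of a Delaunay surface.

The model for all these works is the family of Delaunay's unduloids, which runs from the cylinder to a chain of tangent spheres. They leave open whether the branches of (1.1) do the same. To our knowledge the answer is known only for $N=2$ and $f\equiv1$, where Cerezo, Fernández and Mira [CFM] constructed such a family by means of elliptic functions. We give a positive answer in every dimension and for general $f$.

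Our strategy comes from the work of Gladiali, Grossi and Neves [GGN] on $-\Delta u=|x|^\alpha f(u)$ in the disc. There a change of variables leaves the parameter $\alpha$ only in the angular frequency. Degeneracy then reduces to one equation between that frequency and a negative eigenvalue of a fixed one-dimensional problem. The branches are kept apart by monotonicity in the angle, as in Dancer [D1], and a priori estimates decide where they go. Here the period of the domain takes the place of $\alpha$ (see also [D2], and [CS] for monotonicity along branches of free boundaries).

We write points as $X=(x,z)\in\mathbb R^n\times\mathbb R$ and set $r=|x|$. We fix $M>0$, the maximum of the solutions, and assume

**(H)** $f(M)>0$, and $-\Delta u=f(u)$ has no solution in $\mathbb R^N$ with $0<u\le M=u(0)$.

Let $U_m$ be the solution of

$$U''+\frac{m-1}{r}U'+f(U)=0,\qquad U(0)=M,\quad U'(0)=0.\tag{1.3}$$

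**Proposition 1.1.** *Assume (1.2) and (H). For $m=n$ and $m=N$, the function $U_m$ has a first zero $\rho_m$, and $U_m'<0$ in $(0,\rho_m]$. Moreover, with $\sigma_0=U_n''(\rho_n)/U_n'(\rho_n)$,*

$$
\mu_1:=\inf_{\eta\not\equiv0}\frac{\int_0^{\rho_n}\big((\eta')^2-f'(U_n)\eta^2\big)r^{n-1}dr-\sigma_0\rho_n^{n-1}\eta(\rho_n)^2}{\int_0^{\rho_n}\eta^2r^{n-1}dr}<0,\tag{1.4}
$$

*where $\eta$ ranges over the radial $H^1$ functions in the ball of radius $\rho_n$ of $\mathbb R^n$.*

Thus $U_n(r)$ solves (1.1) in the cylinder $\{r<\rho_n\}$, and $U_N(|X|)$ solves it in the ball $B_{\rho_N}$. We denote by $P_*$ the cylinder solution, regarded as periodic with period

$$T_*=2\pi/\sqrt{-\mu_1}.$$

**Definition 1.2.** Fix $\gamma\in(0,\beta)$. A *periodic solution* consists of $T>0$, $c>0$, a positive function $\varphi\in C^{2,\gamma}(\mathbb R)$, and a solution $u=u(r,z)\in C^{2,\gamma}(\overline\Omega)$ of (1.1) in $\Omega=\{r<\varphi(z)\}$, with $\varphi$ and $u$ even and $T$-periodic in $z$. It is a *Delaunay solution* if

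$$u_r/r<0\ \text{ in }\overline\Omega,\qquad u_z<0\ \text{ in }\overline\Omega\cap\{0<z<T/2\}.$$

In this case $\varphi'<0$ in $(0,T/2)$. We call $u(0,0)=\max u$ the *height*, $R_+=\varphi(0)$ the *bulge radius* and $R_-=\varphi(T/2)$ the *neck radius*.

Periodic solutions are compared in the $C^{2,\gamma}$ norm after the change of variables

$$x=\varphi(z)\,\xi,\qquad y=2\pi z/T,\qquad |\xi|\le1,\quad y\in\mathbb R/2\pi\mathbb Z.\tag{1.5}$$

**Theorem 1.3.** *Assume (1.2) and (H). There is a connected set $\mathcal C$ of periodic solutions such that*

- *i) $P_*\in\mathcal C$, and every other element of $\mathcal C$ is a Delaunay solution of height $M$;*
- *ii) every $\delta\in(0,\rho_n)$ is the neck radius of some element of $\mathcal C$;*
- *iii) $T$, $c$ and $R_+$ lie between two positive constants on $\mathcal C$.*

The next result identifies the end of the branch.

**Theorem 1.4.** *Assume (1.2) and (H). Let $(T_j,c_j,\varphi_j,u_j)$ be any sequence of Delaunay solutions of height $M$ whose neck radii tend to $0$. Then*

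$$T_j\to2\rho_N,\qquad c_j\to|U_N'(\rho_N)|,\qquad \varphi_j(z)\to\sqrt{\rho_N^2-z^2},$$

*the last limit being uniform in $[-\rho_N,\rho_N]$ and in $C^2_{loc}(-\rho_N,\rho_N)$. The functions $u_j$, extended by zero, converge locally uniformly to a function which is a translate of $U_N(|X|)$ in each of the tangent balls $B_{\rho_N}(0,2i\rho_N)$, $i\in\mathbb Z$, and vanishes elsewhere.*

**Remark 1.5.** No nondegeneracy is assumed, and (H) holds in the following cases.

- a) $f>0$ in $(0,M]$, and $f(0)>0$ or $f'(0)>0$. Then $f(s)\ge\lambda s$ in $[0,M]$ for some $\lambda>0$, and $-\Delta-\lambda$ has no positive supersolution in $\mathbb R^N$. This covers $1$, $s$ and $e^s$ for all $M$, and $s-s^3$ for $M<1$.
- b) $N=2$ and $f>0$ in $(0,M]$, because positive superharmonic functions in the plane are constant.
- c) $N\ge3$ and $f(s)=s^p$ with $1<p<\frac{N+2}{N-2}$. Gidas and Spruck [GS] proved that there is then no positive entire solution. This range is optimal, since for $p\ge\frac{N+2}{N-2}$ there is no solution in a ball.

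For the two classical nonlinearities all the radii are explicit. We denote by $I_a$ the modified Bessel function and by $j_a$ the first positive zero of $J_a$.

**Theorem 1.6.** *Let $N\ge2$ and $c=1$. Set $(\varrho,\varrho')=(n,N)$ if $f\equiv1$, and $(\varrho,\varrho')=(j_{n/2-1},j_{N/2-1})$ if $f(s)=s$. Every Delaunay solution satisfies*

$$R_-<\varrho<R_+<\varrho'.\tag{1.6}$$

*There is a connected set of Delaunay solutions, completed by the cylinder of radius $\varrho$, on which $R_-$ takes every value in $(0,\varrho]$. As $R_-\to0$, the domains converge to a chain of tangent balls of radius $\varrho'$. For $f\equiv1$ the set meets the cylinder at the period $2\pi n/t_n$, where $t_n$ is the positive root of $tI_{n/2}(t)=I_{n/2-1}(t)$.*

The bifurcation point in the last statement is the one found in [FMW]. The family of [CFM] is an explicit curve. We do not prove that $\mathcal C$ is a curve, nor that the neck radius determines the solution.

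The estimates rest on the function

$$w=z-r\,u_z/u_r,$$

which gives the point where the normal to a level set of $u$ meets the axis. It is the quotient of a rotational and a translational derivative of $u$, and it turns out to be a weighted capacitary potential of the neck. This one fact bounds the slope of the boundary, gives its regularity, and forces spherical symmetry when the neck closes. Quotients of derivatives are a classical tool, both for symmetry [BCN2] and for free boundary regularity [AC].

Section 2 deals with the linearized problem and with $w$, and Section 3 with the a priori estimates. Proposition 1.1 and Theorems 1.3 and 1.4 are proved in Section 4, and Theorem 1.6 in Section 5.

## 2. Preliminaries

We extend $f$ to a $C^{1,\beta}_{loc}$ function on $\mathbb R$. In this section and in Section 4 we drop the condition $u>0$ from the definition of a periodic solution. We call a periodic solution *admissible* if

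$$v:=-u_r/r>0\quad\text{in }\overline\Omega .$$

Admissible solutions are positive. For every periodic solution $u_r\neq0$ on $\partial\Omega$, because $c>0$ and $\partial\Omega$ is a graph. The hodograph transform of [KN] and the Schauder estimates then give $u\in C^{3,\beta}(\overline\Omega)$ and $\varphi\in C^{3,\beta}$. In particular $v\in C^1(\overline\Omega)$.

Let $\nu$ be the outer normal and set $\sigma=D^2u(\nu,\nu)/u_\nu$ on $\partial\Omega$.

**Lemma 2.1.** *If $Z$ is a Killing field of $\mathbb R^N$, then $\psi=Z\cdot\nabla u$ solves*

$$\Delta\psi+f'(u)\psi=0\ \text{ in }\Omega,\qquad \psi_\nu=\sigma\psi\ \text{ on }\partial\Omega.\tag{2.1}$$

*The function $u_r$ satisfies the same boundary condition and, for $r>0$,*

$$\Delta u_r+f'(u)u_r=\frac{n-1}{r^2}u_r,\qquad v_{rr}+\frac{n+1}{r}v_r+v_{zz}+f'(u)v=0.\tag{2.2}$$

*Proof.* The equations follow by differentiation. Since $DZ$ is antisymmetric, $\nabla u\cdot\nabla\psi=\frac12Z\cdot\nabla|\nabla u|^2$. On $\partial\Omega$ the function $|\nabla u|$ is constant, so this identity reads

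$$u_\nu\psi_\nu=(Z\cdot\nu)\,u_\nu D^2u(\nu,\nu)=\psi\,D^2u(\nu,\nu).$$

The condition for $u_r$ follows from $u_{x_1}=u_rx_1/r$ and $\partial_\nu(x_1/r)=0$. ∎

The equation for $v$ is a Schrödinger equation with bounded potential for a function on $\mathbb R^{n+2}\times\mathbb R$, and it holds weakly across the axis. Hence the strong maximum principle and the Harnack inequality apply to $v$ up to $r=0$.

Let $D=\Omega\cap\{0<z<T/2\}$ and $\Gamma=\partial\Omega\cap\{0<z<T/2\}$. We denote by $\Lambda_1<\Lambda_2$ the first two eigenvalues, with respect to $L^2(D)$, of

$$Q(\psi)=\int_D\big(|\nabla\psi|^2-f'(u)\psi^2\big)-\int_\Gamma\sigma\psi^2$$

on the functions $\psi(r,z)\in H^1(D)$ that vanish for $z=0$ and $z=T/2$. By (1.5) and the min-max formula, they depend continuously on the solution. For the cylinder, separation of variables gives

$$\Lambda_1=\mu_1+(2\pi/T)^2.\tag{2.3}$$

**Lemma 2.2.** *The admissible solutions form an open and closed subset of the set of periodic solutions. If a periodic solution has $u_z\not\equiv0$, the following are equivalent: $\Lambda_1=0$; $\Lambda_2>0$; $u_z$ has no zeros in $\overline\Omega\cap\{0<z<T/2\}$.*

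*Proof.* Openness is clear. A limit of admissible solutions has $v\ge0$, and $v\ne0$ on $\partial\Omega$. So $v>0$ by the strong maximum principle.

By Lemma 2.1, $u_z$ is an eigenfunction of $Q$ with eigenvalue $0$. The first eigenvalue is simple, and it is the only one with an eigenfunction of constant sign. Such an eigenfunction has no zeros in $D$. It has none on $\Gamma$ either, by the Hopf lemma and the boundary condition in (2.1). ∎

**Lemma 2.3.** *For a Delaunay solution, the function $w=z+u_z/v\in C^1(\overline\Omega)$ is a weak solution of*

$$\operatorname{div}(u_r^2\nabla w)=0\ \text{ in }\Omega,\qquad w_\nu=0\ \text{ on }\partial\Omega.\tag{2.4}$$

*It minimizes $\int_Du_r^2|\nabla\zeta|^2$ among the Lipschitz functions $\zeta$ equal to $0$ for $z=0$ and to $T/2$ for $z=T/2$. Moreover $|w-z|\le T/2$ in $\overline\Omega$, and*

$$w=z+\varphi\varphi'\ \text{ on }\partial\Omega,\qquad 0\le-\varphi\varphi'\le z\ \text{ in }[0,T/2].\tag{2.5}$$

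*In particular*

$$B_{R_+}(0)\subset\Omega,\qquad T^2\ge4(R_+^2-R_-^2).\tag{2.6}$$

*Proof.* Let $\psi_i=zu_{x_i}-x_iu_z$. Since $u_{x_i}=-x_iv$, we have $\psi_i=wu_{x_i}$. Both $\psi_i$ and $u_{x_i}$ solve (2.1). Hence the vector field

$$u_{x_i}^2\nabla w=u_{x_i}\nabla\psi_i-\psi_i\nabla u_{x_i}$$

is divergence free and tangent to $\partial\Omega$. Summing over $i$ gives (2.4).

On the planes $z=0$ and $z=T/2$ we have $u_z=0$, so $w=z$ there. The minimizing property follows. Testing (2.4) in $D$ with the negative part of $w$ gives $w\ge0$ in $D$, while $w\le z$ there because $u_z<0$. As $w-z$ is odd and $T$-periodic, $|w-z|\le T/2$ everywhere.

On $\partial\Omega$ we have $u_z=-\varphi'u_r$, which gives (2.5). Integrating, $\varphi(z)^2\ge R_+^2-\operatorname{dist}(z,T\mathbb Z)^2$, and (2.6) follows. ∎

We shall use the following form of the global bifurcation theorem.

**Theorem 2.4** (Shi and Wang [SW, Theorem 4.3]). *Let $E,E'$ be Banach spaces, $V\subset\mathbb R\times E$ open and connected, and $F\in C^1(V,E')$. Assume that $F(k,e_0)=0$ whenever $(k,e_0)\in V$, and that $D_eF$ is Fredholm at every point of $V$. Let $(k_*,e_0)\in V$, and assume that $D_kD_eF$ exists and is continuous near this point. Suppose that $A=D_eF(k_*,e_0)$ has index zero, that its kernel is spanned by some $e_1\ne0$, and that $D_kD_eF(k_*,e_0)e_1$ is not in the range of $A$.*

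*Then $(k_*,e_0)$ lies in the closure of $\mathcal S=\{(k,e)\in V:F(k,e)=0,\ e\ne e_0\}$. Its connected component in $\overline{\mathcal S}$ either is not compact or contains a point $(k,e_0)$ with $k\neq k_*$.*

## 3. A priori estimates

In this section we assume (1.2) and (H) and consider Delaunay solutions. We set $K=\max_{[0,M+1]}(|f|+|f'|)$. The letter $C$ denotes positive constants depending only on $N$, $f$ and $M$.

**Lemma 3.1.** *There is $\varepsilon_0\in(0,1)$ such that every Delaunay solution with height in $[M,M+\varepsilon_0]$ satisfies*

$$C^{-1}\le R_+\le C,\qquad C^{-1}\le c\le C,\qquad |\nabla u|\le C.$$

*Proof.* Suppose that there are solutions with heights tending to $M$ and $R_+\to\infty$. By (2.6) and interior estimates, a subsequence converges to an entire solution with $0\le u\le M=u(0)$. Since $f(s)\ge-Ks$, this solution is positive, which contradicts (H). This gives $\varepsilon_0$ and the bound $R_+\le C$.

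The maximum principle on one period gives $u\le K(R_+^2-r^2)/(2n)$. Evaluating at the origin, we get $R_+\ge C^{-1}$. Comparing normal derivatives at a boundary point with $z=0$, we get $c\le KR_+/n$.

The function $P=|\nabla u|^2+(K+1)u^2$ satisfies $\Delta P\ge2|\nabla u|^2-C$, and $P=c^2$ on $\partial\Omega$. Examining a maximum point of $P$, we obtain $|\nabla u|\le C$.

It follows that $u\ge M/2$ in a ball $B_{1/C}(0)$. The ball $B_{R_+}(0)$ lies in $\Omega$ and touches $\partial\Omega$, and $\Delta u\le Ku$ in it. The Hopf barrier in the annulus between these two balls gives $c\ge C^{-1}$. ∎

For the rest of the section the height belongs to $[M,M+\varepsilon_0]$. The next lemma excludes long thin tubes.

**Lemma 3.2.** *For $0\le z_1\le T/2$ we have $u(0,z_1)\ge C^{-1}\min\{1,T/2-z_1\}$.*

*Proof.* Let $m=u(0,z_1)$. By monotonicity, $u\le m$ in the slab $z_1\le z\le T-z_1$. Let $0<2s\le T/2-z_1$. Move a ball $B_s(Y)$, with centre on the plane $z=T/2$, from infinity towards the axis until it first touches $\partial\Omega$.

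In the annulus $B_{2s}(Y)\setminus B_s(Y)$ let $h$ solve $-\Delta h=K$, with $h=0$ on the inner sphere and $h=m$ on the outer one. The annulus lies in the slab, so $u\le h$ in its intersection with $\Omega$. At the touching point we obtain

$$c\le|\nabla h|\le C\Big(\frac ms+s\Big).$$

Since $c\ge C^{-1}$, this gives $m\ge s/C$ for all $s$ as above that are smaller than a fixed constant. ∎

**Lemma 3.3.** *We have $T\le C$.*

*Proof.* We may assume $T>8$. In $D\setminus\{r=0\}$ set $q=u_z/u_r>0$. By Lemma 2.1,

$$\operatorname{div}(u_r^2\nabla q)=-\frac{n-1}{r^2}u_ru_z\le0,\qquad q_\nu=0\ \text{ on }\Gamma.$$

Let $\zeta$ be Lipschitz and vanish near the axis and near the planes $z=0$, $z=T/2$. Testing with $\zeta^2/q$ and using the Cauchy–Schwarz inequality, we get

$$\int_Du_r^2\zeta^2|\nabla\log q|^2\le4\int_Du_r^2|\nabla\zeta|^2.$$

Since $u_r=O(r)$, a cutoff at distance $t$ from the axis costs $O(t^n)$. We may therefore take $\zeta=\zeta(z)$ supported in $[1,T/2-1]$. Lemma 3.1 then gives

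$$\int_Du_r^2\zeta^2|\nabla\log q|^2\le C\int(\zeta')^2dz.\tag{3.1}$$

To bound the left side from below, fix $z_1\in[1,T/2-1]$. By Lemma 3.2, $u(0,z_1)\ge2m_0$ for a fixed $m_0>0$. Consider the radial segment at height $z_1$ from the axis to the point where $u=m_0$. By the gradient bound, it stays at distance at least $C^{-1}$ from $\partial\Omega$. By the mean value theorem, it contains a point where $v\ge m_0/R_+^2$.

The Harnack inequality along the segment gives $v\ge C^{-1}$ near $(0,z_1)$. The interior gradient estimate for the positive solutions $v$ and $-u_z$ gives $|\nabla\log v|+|\nabla\log(-u_z)|\le C$ there. Since $q=-u_z/(rv)$, there is a fixed $r_0>0$ such that, for $0<r<r_0$ and $z=z_1$,

$$|\partial_r\log q|\ge\frac1{2r},\qquad u_r^2|\nabla\log q|^2\ge\frac{v^2}{4}\ge C^{-1}.$$

So (3.1) yields $\int\zeta^2\le C\int(\zeta')^2$ for all $\zeta\in C_c^\infty(1,T/2-1)$. This bounds $T$. ∎

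**Lemma 3.4.** *For every $\delta>0$ there is $C_\delta$ such that, in a neighbourhood of radius $C_\delta^{-1}$ of any boundary point with $\varphi(z)\ge\delta$, the $C^3$ norms of $\varphi$ and $u$ are at most $C_\delta$.*

*Proof.* All constants in this proof may depend on $\delta$. By (2.5) and Lemma 3.3, $|(\varphi^2)'|\le C$. Hence $\varphi\ge\delta/2$ and $|\varphi'|\le C$ in a neighbourhood of fixed size. On this part of the boundary,

$$-u_r=c\,(1+(\varphi')^2)^{-1/2}\ge c_1>0.$$

Extend $\min\{-u_r,c_1\}$ by $c_1$ outside $\Omega$. By (2.2), the resulting positive function $h$ satisfies $\Delta h\le Ch$ weakly. The complement of $\Omega$ occupies a fixed fraction of each small ball centred on this Lipschitz boundary. The weak Harnack inequality [GT, Theorem 8.18] therefore gives $-u_r\ge C^{-1}$ in a smaller neighbourhood.

In that neighbourhood (2.4) is a uniformly elliptic conormal problem in a Lipschitz domain, and $|w-z|\le C$. The De Giorgi–Nash estimate, applied after flattening and reflection, bounds $w$ in $C^{0,\alpha}$ for some $\alpha\in(0,\beta)$. By (2.5), $\varphi$ is bounded in $C^{1,\alpha}$, and then so is $u$ by [GT, Section 8.11].

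The coefficient $u_r^2$ is now bounded in $C^{0,\alpha}$. The Schauder estimates for conormal problems [L] bound $w$ in $C^{1,\alpha}$, hence $\varphi$ and $u$ in $C^{2,\alpha}$. One more repetition bounds $w$ in $C^{2,\alpha}$, and $\varphi$ and $u$ in $C^{3,\alpha}$. ∎

**Proposition 3.5.** *We have $T\ge C^{-1}$. For every $\delta>0$, each sequence of Delaunay solutions with height in $[M,M+\varepsilon_0]$ and $R_-\ge\delta$ has a subsequence converging to a periodic solution.*

*Proof.* If $R_-\le R_+/2$, the bound on $T$ follows from (2.6) and Lemma 3.1. Otherwise $R_-\ge C^{-1}$, so that $|\sigma|\le C$ by Lemma 3.4, and $x\cdot\nu\ge C^{-1}$ on $\Gamma$. Let $\psi=u_z$. The divergence theorem gives

$$\int_\Gamma\psi^2\,x\cdot\nu=\int_D\big(n\psi^2+2\psi\,x\cdot\nabla_x\psi\big).$$

Together with $Q(\psi)=0$, this implies $\int_D|\nabla\psi|^2\le C\int_D\psi^2$. Since $\varphi$ is decreasing, each point of $D$ is joined to the plane $z=0$, where $\psi=0$, by a segment in $D$ parallel to the axis. Hence $\int_D\psi^2\le T^2\int_D\psi_z^2$, and $T\ge C^{-1}$ follows.

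The second statement follows from this bound, Lemmas 3.1, 3.3 and 3.4, and interior estimates. ∎

## 4. The general existence result

*Proof of Proposition 1.1.* The energy $\frac12(U')^2+\int_0^Uf$ of a solution of (1.3) is nonincreasing. Whenever $U=M$ we therefore have $U'=0$ and $U''<0$, so $U\le M$. If $U_m$ had no zero, it would define an entire solution in $\mathbb R^N$, against (H).

Suppose that $U'$ vanishes at a first point $r_1\in(0,\rho_m)$. Then $f(U(r_1))\le0$, and equality is excluded by uniqueness for the Cauchy problem. The energy then prevents $U$ from descending below $U(r_1)$, a contradiction. Finally, $U'(\rho_m)<0$ by the Hopf lemma.

By (2.2), the numerator in (1.4) at $\eta=U_n'$ equals $-(n-1)\int_0^{\rho_n}(U_n')^2r^{n-3}dr\le0$. So $\mu_1\le0$. If $\mu_1=0$, then $U_n'$ is a first eigenfunction. This is impossible, since first eigenfunctions do not vanish at $r=0$. ∎

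We denote by $\eta_1>0$ a function that achieves $\mu_1$, and we set $k=2\pi/T$ and $k_*=\sqrt{-\mu_1}$.

*Proof of Theorem 1.3.* We want to fix the height while keeping the symmetry under translation by half a period. To this end let $0<\varepsilon\le\varepsilon_0$, put $a=u(0,0)$ and $b=u(0,T/2)$, and impose

$$a+b+\sqrt{(a-b)^2+4\varepsilon^2}-2\varepsilon=2M.\tag{4.1}$$

This implies $M\le\max\{a,b\}\le M+\varepsilon$. If $a=b$, it implies $a=M$.

**Step 1: the equation and its linearization.** We use the variables (1.5), and call $\tilde u(\xi,y)$ the transform of $u$. Let $E$ be the space of triples $e=(\varphi,\tilde u,c)$, where $c\in\mathbb R$, the functions $\varphi$ and $\tilde u$ are $C^{2,\gamma}$ and even in $y$, and $\tilde u$ is radial in $\xi$ and vanishes for $|\xi|=1$. On $V_0=\{k>0,\ \varphi>0,\ c>0\}$ define $F(k,e)$ by the three components

$$\Delta u+f(u),\qquad \tfrac12\big(|\nabla u|^2-c^2\big)\big|_{\partial\Omega},\qquad \text{left side minus right side of (4.1)},$$

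written in the variables $(\xi,y)$. It takes values in the corresponding symmetric subspace of $C^{0,\gamma}\times C^{1,\gamma}\times\mathbb R$. Since $\gamma<\beta$, $F$ is of class $C^1$, and it is polynomial in $k$. The cylinder gives a point $e_0$ with $F(k,e_0)=0$ for all $k$.

At a zero of $F$, to a variation $(\dot\varphi,\dot{\tilde u})$ we associate

$$\psi=\dot{\tilde u}-\frac{\dot\varphi}{\varphi}\,ru_r .$$

We have $u\in C^{3,\gamma}$ and $u_r\ne0$ on $\partial\Omega$. So this is an isomorphism onto the even, periodic, axially symmetric functions in $C^{2,\gamma}(\overline\Omega)$, with $\dot\varphi=-\psi/u_r$ on $\partial\Omega$. By Lemma 2.1, $\frac12\partial_r|\nabla u|^2=u_\nu\sigma u_r$ on $\partial\Omega$. The first two components of $D_eF$ are therefore

$$\Delta\psi+f'(u)\psi,\qquad u_\nu(\psi_\nu-\sigma\psi)-c\,\dot c.\tag{4.2}$$

This is a Robin problem, with one extra unknown $\dot c$ and one extra scalar equation. Hence $D_eF$ is Fredholm of index zero at every zero of $F$.

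The points of $V_0$ where $D_eF$ is Fredholm form an open set. Let $V$ be its component containing the line of cylinders.

**Step 2: bifurcation.** At $(k_*,e_0)$, expand an element of the kernel as $\psi=\sum_{j\ge0}\psi_j(r)\cos jy$. For $j\ge1$, the function $\psi_j$ is either zero or an eigenfunction of the form in (1.4), with eigenvalue $-j^2k_*^2=j^2\mu_1$. Hence $\psi_j=0$ for $j\ge2$, and $\psi_1$ is a multiple of $\eta_1$.

The linearization of (4.1) is $\dot a+\dot b=0$, that is, $\psi_0(0)=0$. Uniqueness for the radial equation gives $\psi_0\equiv0$, and then $\dot c=0$. So the kernel is spanned by $\eta_1\cos y$.

At the cylinder, $k$ enters (4.2) only through the term $k^2\psi_{yy}$. Thus $D_kD_eF$ maps the generator of the kernel to $(-2k_*\eta_1\cos y,0,0)$. This is not in the range of $D_eF$, as one sees by multiplying the equation by $\eta_1\cos y$ and integrating by parts. Theorem 2.4 applies and gives a component $\mathcal C_\varepsilon$ of $\overline{\mathcal S}$ through $P_*$. It is closed in $V_0$, because all zeros of $F$ are Fredholm points.

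**Step 3: the shape of the solutions.** By Lemma 2.2 all elements of $\mathcal C_\varepsilon$ are admissible. An admissible zero of $F$ with $u_z\equiv0$ has $a=b=M$, so it is the cylinder $e_0$. Hence admissible elements of $\mathcal S$ have $u_z\not\equiv0$.

We claim that $\Lambda_1=0$ on $\mathcal C_\varepsilon$. This holds at $P_*$ by (2.3), and it is a closed condition. If it holds at a point of $\mathcal C_\varepsilon$, then $\Lambda_2>0$ in a neighbourhood. By Lemma 2.2, $\Lambda_1=0$ at the points of $\mathcal S$ in that neighbourhood, and hence at those of $\overline{\mathcal S}$. So the condition is also open, and the claim follows.

By (2.3), the only cylinder in $\mathcal C_\varepsilon$ is $P_*$. Theorem 2.4 then shows that $\mathcal C_\varepsilon$ is not compact.

By Lemma 2.2, $\mathcal C_\varepsilon$ is the union of the closed sets $\mathcal C_\varepsilon^\pm$ on which $\mp u_z\ge0$ in $D$. They meet only at $P_*$, so both are connected. Translation by half a period exchanges them, so neither is compact. Apart from $P_*$, the set $\mathcal C_\varepsilon^+$ consists of Delaunay solutions with height in $[M,M+\varepsilon]$. By Proposition 3.5, $\mathcal C_\varepsilon^+\cap\{R_-\ge\delta\}$ is compact for every $\delta>0$. Therefore $\inf R_-=0$ on $\mathcal C_\varepsilon^+$.

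**Step 4: the limit $\varepsilon\to0$.** Fix $\delta\in(0,\rho_n)$. In a connected Hausdorff space, every component of a proper compact subset meets the boundary of that subset. Hence the component of $P_*$ in $\mathcal C_\varepsilon^+\cap\{R_-\ge\delta\}$ contains a solution with $R_-=\delta$.

By Proposition 3.5, these components lie in a compact set independent of $\varepsilon$. Along a sequence $\varepsilon\to0$ they converge, in the Hausdorff distance, to a compact connected set $\mathcal C^\delta$. This set contains $P_*$ and a solution with $R_-=\delta$.

The elements of $\mathcal C^\delta$ are admissible and satisfy $u(0,0)=M$, $\Lambda_1=0$, and $u_z\le0$ in $D$. By Lemma 2.2 and (2.3), each of them is either $P_*$ or a Delaunay solution. The set $\mathcal C=\bigcup_\delta\mathcal C^\delta$ therefore satisfies i) and ii). Statement iii) follows from Lemmas 3.1 and 3.3 and Proposition 3.5. ∎

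*Proof of Theorem 1.4.* Write $\delta_j$ for the neck radius. By Section 3, along a subsequence we have $T_j\to T>0$ and $\varphi_j(0)\to R>0$. Also, the functions $u_j$, extended by zero, converge locally uniformly to a Lipschitz function $u$ which is nonincreasing in $r$. It suffices to identify these limits.

The gradient bound gives $u_j(0,T_j/2)\le C\delta_j$. Together with Lemma 3.2, this yields

$$u(0,z)>0\ \text{ for }|z|<T/2,\qquad u(0,T/2)=0.\tag{4.3}$$

The open set $G=\{u>0\}\cap\{|z|<T/2\}$ is thus connected, and $u_j\to u$ in $C^3_{loc}(G)$. The function $v=-u_r/r\ge0$ is not identically zero in $G$, since $u(0,0)=M$ and $u(R,0)=0$. So $v>0$ in $G$, and $w_j\to w=z+u_z/v$ in $C^1_{loc}(G)$.

Let $d_j$ be the distance from the centre $(0,T_j/2)$ of the neck. Define $\zeta_j=T_j/2$ where $d_j\le\delta_j$, and $\zeta_j=0$ where $d_j\ge\sqrt{\delta_j}$. In between, let $\zeta_j$ be affine in $\log d_j$. For large $j$ this is a competitor in Lemma 2.3. Since $N\ge2$,

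$$\int_{D_j}(\partial_ru_j)^2|\nabla w_j|^2\le C\int|\nabla\zeta_j|^2\le\frac C{|\log\delta_j|}\to0.$$

Hence $w$ is constant in $G\cap\{z>0\}$. As $w$ is odd in $z$, we get $w\equiv0$, that is,

$$zu_r-ru_z=0\quad\text{in }G.$$

Take $X\in G$, and follow the circle centred at the origin in its meridian plane down to $z=0$. This arc stays in the slab $|z|<T/2$, and $u$ is constant along it as long as it is positive. So $u(X)=u(|X|,0)$. The function $u(\cdot,0)$ therefore solves (1.3) with $m=N$ where it is positive. It follows that $u=U_N(|X|)$ in $G$, that $G\subset B_{\rho_N}$, and that $R\ge\rho_N$. By (4.3), $T=2\rho_N$.

By (2.6), $u$ is a nonnegative solution in $B_R$, hence positive there. So $R=\rho_N$ and $G=B_{\rho_N}$.

It remains to treat the profiles. Let $z_1\in(0,\rho_N)$. By (2.6), $\liminf\varphi_j(z_1)\ge(\rho_N^2-z_1^2)^{1/2}$. Suppose that a subsequence tends to a larger number $\ell$. Since $\varphi_j$ is monotone, $u$ is then a nonnegative solution in $\{r<\ell,\ |z|<z_1\}$, hence positive there. This contradicts $G=B_{\rho_N}$.

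So $\varphi_j$ converges pointwise to the profile of the ball, and uniformly by monotonicity. Lemma 3.4 gives the convergence of $\varphi_j$ in $C^2_{loc}$, and that of $\nabla u_j$ up to the boundary near $z=0$. In particular $c_j\to|U_N'(\rho_N)|$. ∎

## 5. The case of the torsion problem and of the first eigenvalue

Both nonlinearities satisfy (H) for every $M>0$, by Remark 1.5, and both problems have a scaling that normalizes $c$.

*Proof of Theorem 1.6.* Let $f\equiv1$ and $c=1$. By (2.6) and the maximum principle, a Delaunay solution satisfies

$$u\ge\frac{R_-^2-r^2}{2n}\ \text{ in }\{r<R_-\},\qquad u\le\frac{R_+^2-r^2}{2n}\ \text{ in }\Omega,\qquad u\ge\frac{R_+^2-|X|^2}{2N}\ \text{ in }B_{R_+}.$$

None of these is an identity. We apply the Hopf lemma at a boundary point of the neck for the first inequality, and at a boundary point of the bulge for the other two. This gives $R_-/n<1$, $R_+/n>1$ and $R_+/N<1$, which is (1.6). The same inequalities place the height between $n^2/(2N)$ and $N^2/(2n)$.

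The map $u\mapsto\lambda^{-2}u(\lambda\,\cdot)$ preserves the equation. We apply it, with $\lambda=c$, to each element of the set $\mathcal C$ of Theorem 1.3. By iii), we obtain a connected set with Neumann constant $1$. It contains the cylinder of radius $n$, and the infimum of $R_-$ on it is $0$. So $R_-$ takes every value in $(0,n]$.

A sequence with $c=1$ and $R_-\to0$ can be brought to height $1$ with scaling factors bounded above and away from zero. By Theorem 1.4 its limit is a chain of tangent balls. These have Neumann constant $1$, hence radius $N$.

For the cylinder of radius $n$ we have $\sigma_0=1/n$ and $\eta_1(r)=r^{1-n/2}I_{n/2-1}(k_*r)$. The condition $\eta_1'(n)=\sigma_0\eta_1(n)$ becomes $tI_{n/2}(t)=I_{n/2-1}(t)$ with $t=nk_*$. Any positive root yields a positive eigenfunction, so the root is unique.

Now let $f(s)=s$, so that $\rho_m=j_{m/2-1}$. The positive function $u$ is the first Dirichlet eigenfunction of $\Omega$ among $T$-periodic functions, with eigenvalue $1$. The inclusions $\{r<R_-\}\subset\Omega\subset\{r<R_+\}$ are strict, so domain monotonicity gives $R_-<\rho_n<R_+$.

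In $B_{R_+}$, the function $u$ is a positive solution which does not vanish identically on the boundary. The first eigenvalue of this ball is therefore larger than $1$, that is, $R_+<\rho_N$. Multiplying $u$ by a constant does not change the domain, so the remaining statements follow from Theorems 1.3 and 1.4. ∎
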